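\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nov}{Nov}
\DeclareMathOperator{\Stab}{Stab}

\title{Locally quasi-convex groups in $\SL_{42}(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

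\begin{abstract}
We prove that every locally quasi-convex, hyperbolic and virtually compact special group has a finite-index subgroup that embeds in $\SL_{42}(\Z)$ and acts geometrically on a CAT(0) cube complex of dimension at most three. In particular, one-relator groups with torsion are virtually linear over the integers in a degree that does not depend on the group.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{virtual degree} of a group is the least $n$ for which one of its finite-index subgroups embeds in $\SL_n(\Z)$. It is finite for virtually compact special groups by the work of Haglund--Wise \cite{HW08}, and hence for one-relator groups with torsion \cite{Wis21} and for cubulated hyperbolic groups \cite{Ago13}. The representations in question pass through a right-angled Artin group with one generator for each hyperplane of a finite special cover, and so the construction gives no uniform control on their degree.

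This leaves the problem of whether one degree can serve for a whole class of such groups. Thurston asked the corresponding question for real representations of three-manifold groups \cite[Problem 3.33]{Kir97}, and Button \cite{But16} studied the least degrees of right-angled Artin and free-by-cyclic groups. There is a parallel problem for the dimension of the cube complex. Jankiewicz \cite{Jan20} showed that $C'(1/6)$ groups have unbounded cubical dimension, whereas Woodhouse \cite[Theorem 6.2]{Woo18} proved that a tubular group acting freely on a finite-dimensional CAT(0) cube complex virtually acts freely on one of dimension three. As far as we know, neither problem had been resolved for one-relator groups with torsion, even if complex matrices are allowed.

We resolve both for the special groups that are \emph{locally quasi-convex}, meaning that all of their finitely generated subgroups are quasi-convex.

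\begin{theorem}\label{main}
Let $H$ be a locally quasi-convex, hyperbolic and virtually compact special group. Then $H$ has a finite-index subgroup that
\begin{enumerate}[(a)]
\item\label{main a} embeds in $\SL_{42}(\Z)$,
\item\label{main b} acts freely on a product of three trees, and
\item\label{main c} acts freely and cocompactly on a CAT(0) cube complex of dimension at most three.
\end{enumerate}
\end{theorem}

One has to pass to a finite-index subgroup: a one-relator group whose relator is a $p$th power, with $p$ prime, contains an element of order $p$, and so does not embed in $\GL_n(\Z)$ for $n<p-1$. We have no reason to think that $42$ is optimal.

Linton proved that the groups in Theorem~\ref{main} are virtually free-by-cyclic \cite[Appendix A]{FLS26}, where the free kernel may have infinite rank. For the one-relator groups below this is a theorem of Kielak--Linton \cite{KL24}. We rely on this structure throughout. Our argument does not apply to hyperbolic groups of the form $F_n\rtimes\Z$, which are not locally quasi-convex; see Conjecture~\ref{conj}.

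\subsection{Applications}

The \emph{primitivity rank} $\pi(w)$ of an element $w$ of a free group is the least rank of a subgroup containing $w$ as an imprimitive element. The one-relator group with relator $w$ has torsion precisely when $\pi(w)=1$, and has negative immersions precisely when $\pi(w)\geqslant3$ \cite{LW22}. In both cases it is hyperbolic and virtually compact special \cite{Wis21,Lin25a}, and Linton showed that it is locally quasi-convex \cite[Theorem 1.4]{Lin25b}.

\begin{corollary}
The conclusions of Theorem~\ref{main} hold for every finitely generated one-relator group with torsion or with negative immersions.
\end{corollary}

By a result of Puder \cite{Pud15}, this includes generic one-relator groups on three or more generators.

A second source of examples comes from automorphisms of free groups. If $\phi$ is fully irreducible and atoroidal, then the finitely generated infinite-index subgroups of $F_n\rtimes_\phi\Z$ are locally quasi-convex and hyperbolic; this combines results of Mutanguha and Linton, see \cite[Section 1.1]{Lin25b}. They are virtually compact special by Lemma~\ref{splitting} below and Wise's theorem on quasi-convex hierarchies \cite[Theorem 13.3]{Wis21}.

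\begin{corollary}
Let $\phi$ be a fully irreducible atoroidal automorphism of $F_n$. The conclusions of Theorem~\ref{main} hold for every finitely generated subgroup of infinite index in $F_n\rtimes_\phi\Z$.
\end{corollary}

\subsection{Overview}

All of our groups will virtually embed in one explicit group $\Lambda$. Equip $E=\Z^3$ with the quadratic form
\[
q(x,y,z)=y^2-3x^2-3z^2 .
\]
Descent at the prime $3$ shows that $q$ vanishes only at the origin. Let $A=E\rtimes\mathrm O(q,\Z)$ be the group of affine isometries of $E$. The group $A^3$ acts on $\Omega=\Z/3\times E$, with one factor acting on each copy of $E$. We put
\[
W=\langle s_\omega\ (\omega\in\Omega)\mid s_\omega^2\rangle,\qquad \Lambda=W\rtimes A^3 .
\]

A \emph{labelled tree} for a group $G$ consists of a tree $T$ on which $G$ acts without inversions, a homomorphism $f\colon G\to A^3$ that is injective on vertex stabilisers, and an $f$-equivariant map $\lambda$ from the unoriented edges of $T$ to $\Omega$ under which distinct edges with a common vertex have distinct images. Most of the article is spent on the following statement.

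\begin{theorem}\label{labelled}
Let $H$ be as in Theorem~\ref{main}, and suppose that it is not virtually free. Some torsion-free finite-index subgroup $G_0\leqslant H$ has a labelled tree $T$. Moreover, there are homomorphisms $\alpha_0,\alpha_1$ from $G_0$ to free groups such that every vertex stabiliser of $T$ is mapped injectively by at least one of them.
\end{theorem}

In Section~\ref{sec slabs} we realise the free kernel of a finite-index subgroup of $H$ as the fundamental group of a bi-infinite chain of graphs, which we call levels. In Section~\ref{sec L2} we show that two distant levels are jointly $L^2$-independent. In Section~\ref{sec buffers} we use Kielak's theorem on Novikov homology to turn this into a vanishing statement for cohomology with coefficients in $\mathfrak{sl}_2$. Long stretches of the chain then act as buffers, across which a generic representation into $\SL_2$ can be joined to the trivial one. In Section~\ref{sec trees} we use buffers twice, first to construct the maps $\alpha_j$ and then to construct the labels.

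Section~\ref{sec linear} contains the two remaining ingredients.

\begin{proposition}\label{linear}
The group $\Lambda$ embeds in $\GL_{42}(\Z)$, and every group with a labelled tree embeds in $\Lambda$.
\end{proposition}

\begin{proposition}\label{cubes}
Let $G$ be a torsion-free locally quasi-convex hyperbolic group acting without inversions on trees $T_1,\dots,T_n$, with free diagonal action on their product. Then $G$ acts freely and cocompactly on a CAT(0) cube complex of dimension at most $n$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Finitely generated free groups embed in $\SL_2(\Z)$ and act freely and cocompactly on trees, so we may assume that $H$ is not virtually free. Take $G_0$ and $T$ from Theorem~\ref{labelled}. By Proposition~\ref{linear}, a subgroup of $G_0$ of index at most two satisfies \ref{main a}. Let $G_0$ act on the Cayley trees of the two free groups through $\alpha_0$ and $\alpha_1$. A non-trivial element that fixes a point of $T$ is hyperbolic on one of these trees, which gives \ref{main b}. Proposition~\ref{cubes} then gives \ref{main c}.
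\end{proof}

\section{Free-by-cyclic groups and slabs}\label{sec slabs}

We need a symmetric form of the presentation found by Feighn--Handel. Refinements of this kind are due to Linton \cite{Lin25c}; the one we use has a short proof.

\begin{lemma}\label{splitting}
Let $G=N\rtimes\langle t\rangle$ be finitely generated, with $N$ free. Then $G$ is an HNN-extension with stable letter $t$ of a finitely generated subgroup $V\leqslant N$, in which both associated subgroups $C$ and $tCt^{-1}$ are free factors of $V$.
\end{lemma}

\begin{proof}
For $P\leqslant N$ write $P_n=t^nPt^{-n}$. By \cite[Proposition 2.3]{FH99}, the group $G$ is an HNN-extension with stable letter $t$ of a finitely generated subgroup $V'=C'*J$ of $N$, with associated subgroups $C'$ and $C'_1$. Thus $N$ is the amalgam of the groups $V'_n$ along the groups $C'_n$. Writing $N_{<n}=\langle V'_i : i<n\rangle$, we have $C'_n\leqslant N_{<n}$ and
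\begin{equation}\label{free product}
N=N_{<n}*J_n*J_{n+1}*\cdots .
\end{equation}
Let $C$ be the smallest free factor of $N$ containing $C'$. It is finitely generated and lies in $N_{<0}$. Hence $V=C*J$ is a free factor of $N$. It contains $C'_1$, and therefore $C_1$. Being free factors of $N$, both $C$ and $C_1$ are free factors of $V$.

The abstract HNN-extension of $V$ conjugating $C$ to $C_1$ maps onto $G$. The kernel of its map to $\Z$ is the ascending union, as $n\to-\infty$, of the free products $C_n*J_n*J_{n+1}*\cdots$. Each of these maps injectively to $N$ by \eqref{free product}.
\end{proof}

Until the end of Section~\ref{sec trees}, we fix $H$ as in Theorem~\ref{labelled} and a finite-index subgroup $G=N\rtimes\langle t\rangle$ with $N$ free, which exists by \cite[Appendix A]{FLS26}. We also fix a splitting as in Lemma~\ref{splitting}; since $G$ is not free, $C$ is non-trivial. Finitely generated subgroups of $G$ are quasi-convex, and hence separable \cite[Theorem 1.3]{HW08}.

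Let $X$ be the associated graph of spaces, obtained from a rose for $V$ by attaching $K\times[0,1]$, where $K$ is a rose for $C$. We subdivide so that $K\times\{1/2\}$ is a subcomplex. Its lifts $K_n$, $n\in\Z$, to the infinite cyclic cover of $X$ are the \emph{levels}. For $a\leqslant b$, the \emph{slab} $X[a,b]$ is the finite connected subcomplex between $K_a$ and $K_b$, and its boundary is $K_a\cup K_b$. If $S$ is a cover of a slab, then $\partial S$ denotes the preimage of the boundary. Covers are not assumed to be connected.

\begin{lemma}\label{slabs}
Slabs have the following properties.
\begin{enumerate}[(1)]
\item\label{slab 1} If $S'\subseteq S$ are slabs, then the pair $(S,S')$ is homotopy equivalent to a pair consisting of a finite rose and a subrose.
\item\label{slab 2} There is $k\geqslant1$ such that, whenever $b+k\leqslant c$, all conjugates in $N$ of $\pi_1X[a,b]$ and of $\pi_1X[c,d]$ intersect trivially.
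\item\label{slab 3} Let $a\leqslant a'<b'\leqslant b$, let $S$ be a cover of $X[a,b]$, and let $S'\subseteq S$ be the preimage of $X[a',b']$. For any local system $M$ on $S$, if $H^2(S',\partial S';M)=0$ then $H^2(S,\partial S;M)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Slabs are aspherical, and lengthening a slab by one step amalgamates its fundamental group with $V$ along a free factor of $V$. This gives \ref{slab 1}.

An element of an intersection as in \ref{slab 2} preserves two disjoint subtrees of the Bass--Serre tree of $G$, and so fixes the bridge between them. It therefore fixes at least $k+1$ edges. The quasi-convex subgroup $C$ has finite height \cite{GMRS98} and $G$ is torsion-free, so for large $k$ the element is trivial.

For \ref{slab 3}, let $O$ be the preimage of $X[a,a']\cup X[b',b]$. In the exact sequence
\[
H^2(S,O;M)\to H^2(S,\partial S;M)\to H^2(O,\partial S;M)
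\]
the first term is $H^2(S',\partial S';M)$ by excision, and the last vanishes by \ref{slab 1}.
\end{proof}

We will glue representations using the following language. Given a group $P$, a \emph{$P$-connection} $\sigma$ on a $2$-complex assigns an element of $P$ to each oriented edge, so that opposite orientations receive inverse elements and the product around every $2$-cell is trivial. It is \emph{trivial} on a subcomplex if it takes the value $1$ on all of its edges. If $P$ acts linearly on $M$, we write $M_\sigma$ for the resulting local system.

Suppose that the complex is connected. For a vertex $x$ of its universal cover, let $\sigma(x)$ be the product along a path from the base vertex to $x$. Then $\sigma(gx)=f(g)\sigma(x)$ for a homomorphism $f$ from the fundamental group to $P$, the \emph{holonomy} of $\sigma$.

\section{\texorpdfstring{$L^2$}{L2}-independence of distant levels}\label{sec L2}

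If $P$ is a torsion-free group satisfying the strong Atiyah conjecture, we denote by $\D(P)\supseteq\Q P$ its Linnell skew-field. This applies to free groups \cite{Lin93} and to RFRS groups \cite[Proposition 4.2]{Kie20}. Dimensions of homology with coefficients in $\D(P)$ are $L^2$-Betti numbers, and so they are multiplicative in finite covers. An inclusion $P'\leqslant P$ induces an inclusion $\D(P')\subseteq\D(P)$. See \cite[Chapter 10]{Luc02} for these facts. If $P'$ is free of rank $r$, then
\begin{equation}\label{rank}
\dim H_1(P';\D(P))=\max\{r-1,0\}.
\end{equation}

Following Antol\'in--Jaikin-Zapirain \cite{AJZ22}, we call $P'$ \emph{$L^2$-independent} in $P$ if the map $H_1(P';\D(P))\to H_1(P;\D(P))$ is injective. A subgroup of a free group is \emph{compressed} if it lies in no subgroup of smaller rank. Jaikin-Zapirain related the two notions \cite[Corollary 1.2]{JZ24}.

\begin{theorem}\label{jaikin}
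A finitely generated compressed subgroup of a finitely generated free group is $L^2$-independent.
\end{theorem}

Each end of a slab is a free factor, and so is $L^2$-independent. We need the two ends to be independent of each other.

\begin{proposition}\label{independent}
There is $m\geqslant1$ such that $S=X[0,m]$ satisfies
\[
H_2(S,\partial S;\D(\pi_1S))=0 .
\]
\end{proposition}

\begin{proof}
Let $r$ be the rank of $C$, and put $m=2rk$. All homology in this proof has coefficients in $\D(\pi_1S)$. Since $H_2(S)=0$, we have to show that
\[
H_1(K_0)\oplus H_1(K_m)\to H_1(S)
\]
is injective.

Choose paths making $\pi_1K_0$ and $\pi_1K_m$ into subgroups of $\pi_1S$, and let $L$ be a subgroup of least rank containing both. Then $L$ is compressed and has rank at most $2r$. Let $Z\to S$ be the corresponding cover. The graphs $K_0$ and $K_m$ lift to $Z$, and $H_1(Z)\to H_1(S)$ is injective by Theorem~\ref{jaikin}.

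Let $Z_{\leqslant n}$, $Z_n$ and $Z_{\geqslant n}$ be the preimages of $X[0,n]$, $K_n$ and $X[n,m]$. By Lemma~\ref{slabs}\ref{slab 1}, the maps
\[
H_1(Z_{\leqslant0})\to H_1(Z_{\leqslant k})\to\dots\to H_1(Z_{\leqslant 2rk})=H_1(Z)
\]
are injective. There are $2r$ of them and the last space has dimension at most $2r-1$. Hence one of them, say $H_1(Z_{\leqslant n-k})\to H_1(Z_{\leqslant n})$, is an isomorphism.

We claim that every component of $Z_n$ has cyclic fundamental group. Suppose that a component $P$ does not, and let $Z'$ be the component of $Z_{\leqslant n}$ containing it. The rank $\rho$ of $\pi_1Z'$ is finite and at least two. Let $\rho_1,\dots,\rho_s$ be the ranks of the non-trivial fundamental groups of components of $Z'\cap Z_{\leqslant n-k}$. Up to homotopy these components are disjoint subgraphs of a graph, so $\sum\rho_i\leqslant\rho$. The isomorphism and \eqref{rank} give $\sum(\rho_i-1)=\rho-1>0$. Therefore $s=1$ and $\rho_1=\rho$. A free factor of full rank is the whole group, so $\pi_1Z'$ is conjugate into $\pi_1X[0,n-k]$. Then so is $\pi_1P$, contradicting Lemma~\ref{slabs}\ref{slab 2}.

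By the claim and \eqref{rank} we have $H_1(Z_n)=0$. The Mayer--Vietoris sequence now shows that $H_1(Z_{\leqslant n})\oplus H_1(Z_{\geqslant n})$ embeds in $H_1(Z)$, and hence in $H_1(S)$. Finally, $H_1(K_0)$ embeds in the first summand and $H_1(K_m)$ in the second, because each of them embeds in $H_1(S)$.
\end{proof}

\section{Buffers}\label{sec buffers}

The goal of this section is to replace the skew-field in Proposition~\ref{independent} by a three-dimensional representation that is trivial on the boundary. We start with one-dimensional representations.

For a homomorphism $\psi\colon Q\to\Z$, the \emph{Novikov ring} $\Nov(Q,\psi)$ consists of the formal rational combinations of elements of $Q$ having, for each $c$, only finitely many terms with $\psi\leqslant c$. We use the following case of a theorem of Kielak \cite[Theorem 5.2]{Kie20}, obtained by applying it to a chain complex with two terms.

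\begin{theorem}\label{kielak}
Let $Q_1$ be a non-trivial finitely generated RFRS group, and let $\delta$ be a map of finitely generated free $\Q Q_1$-modules that becomes surjective over $\D(Q_1)$. There are a finite-index subgroup $Q_2\leqslant Q_1$ and a homomorphism $\psi\colon Q_2\to\Z$ such that $\delta$, viewed as a map of $\Q Q_2$-modules, becomes surjective over $\Nov(Q_2,\psi)$.
\end{theorem}

Fix $k$ and $m$ as in Lemma~\ref{slabs} and Proposition~\ref{independent}, and put $\ell=m+2k$. Given an integral $1$-cocycle $\psi$ and $z\in\CC^\times$, let $\CC_z$ be the rank-one local system defined by the connection $z^\psi$.

\begin{proposition}\label{twist}
There are a finite connected cover $\widehat S\to X[0,\ell]$ and an integral $1$-cocycle $\psi$ on $\widehat S$, vanishing on $\partial\widehat S$, with the following property. For every finite cover $S'\to\widehat S$, we have $H^2(S',\partial S';\CC_z)=0$ for all but finitely many $z$.
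\end{proposition}

\begin{proof}
Write $S=X[0,\ell]$ and $R=X[k,k+m]$. By Lemma~\ref{slabs}, the groups $\pi_1K_0$, $\pi_1R$ and $\pi_1K_\ell$ form a malnormal family in the free group $\pi_1S$, which is therefore hyperbolic relative to them \cite[Theorem 7.11]{Bow12}. Let $Q$ be the quotient of $\pi_1S$ by the normal closure of finite-index normal subgroups $N_0\leqslant\pi_1K_0$ and $N_\ell\leqslant\pi_1K_\ell$. If these subgroups avoid a certain finite set of non-trivial elements, then $\pi_1R$ embeds in $Q$, by the Dehn filling theorem \cite[Theorem 1.1]{Osi07}. If they lie in certain finite-index subgroups, then $Q$ is virtually special, by Wise's malnormal special quotient theorem for the family $\{\pi_1K_0,\pi_1K_\ell\}$; see \cite[Theorem 12.2]{Wis21} or \cite{AGM16}. We arrange both.

By \cite{HW08,Ago08}, the group $Q$ has a torsion-free RFRS subgroup $Q_1$ of finite index. For a finite-index subgroup $Q_i\leqslant Q_1$, let $S_i\to S$ be the corresponding cover and $R_i\subseteq S_i$ the preimage of $R$. The fundamental group of a component of $\partial S_i$ has finite, and hence trivial, image in $Q_i$. The fundamental group of a component of $R_i$ embeds in $Q_i$.

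Proposition~\ref{independent} and multiplicativity give $H_2(P,\partial P;\D(\pi_1P))=0$ for each component $P$ of $R_1$. Extending scalars and dualising, we obtain
\[
H^2(R_1,\partial R_1;\D(Q_1))=0 .
\]
Consider the finitely supported rational cochains on the preimage of $(R,\partial R)$ in the $Q$-cover of $S$. They form a complex of finitely generated free $\Q Q_i$-modules, which after extension of scalars computes the cohomology of $(R_i,\partial R_i)$ with coefficients in any ring containing $\Q Q_i$. Theorem~\ref{kielak}, applied to the top coboundary map, gives $Q_2$ and $\psi$ with
\[
H^2(R_2,\partial R_2;\Nov(Q_2,\psi))=0 .
\]
Put $\widehat S=S_2$. The class of $\psi$ in $H^1(\widehat S;\Z)$ is zero on $\partial\widehat S$, so we may represent it by a cocycle vanishing there.

Let $P$ be a component of $R_2$. The top coboundary matrix of $(P,\partial P)$ has entries in $\Z\pi_1P$ and has a right inverse over $\Nov(Q_2,\psi)$. Deleting from this inverse all terms outside the subgroup $\pi_1P\leqslant Q_2$ leaves a right inverse over $\Nov(\pi_1P,\psi)$. Thus $H^2(P,\partial P;M)=0$ for every $\Nov(\pi_1P,\psi)$-module $M$.

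Now let $S'\to\widehat S$ have degree $d$, and let $P'$ be the preimage of $P$. Let $g\in\pi_1P$ act on $M=\Q((z))^d$ as $z^{\psi(g)}$ times the permutation matrix given by the cover. This action extends to the Novikov ring, so $H^2(P',\partial P';\Q((z)))=0$ by Shapiro's lemma. The top coboundary matrix of $(P',\partial P')$ over $\Q[z^{\pm1}]$ is therefore surjective over the field of fractions, and stays surjective under all but finitely many specialisations of $z$. There are finitely many components $P$, and Lemma~\ref{slabs}\ref{slab 3} finishes the proof.
\end{proof}

We next realise $E$ inside $\mathfrak{sl}_2(\R)$. Put
\[
\mathbf i=\begin{pmatrix}\sqrt3&0\\0&-\sqrt3\end{pmatrix},\qquad
\mathbf j=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
\mathbf k=\mathbf{ij}=\begin{pmatrix}0&\sqrt3\\ \sqrt3&0\end{pmatrix},
\]
and identify $(x,y,z)\in E$ with $x\mathbf i+y\mathbf j+z\mathbf k$, so that $q$ is the determinant. Then $\Z\oplus E$ is a ring of matrices. Its elements of determinant one form a group $\Gamma\leqslant\SL_2(\R)$, and conjugation gives a homomorphism $\Ad\colon\Gamma\to\mathrm O(q,\Z)$ with kernel $\{\pm1\}$.

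The elements $a_1=2+\mathbf i$ and $a_2=2+\mathbf k$ lie in $\Gamma$. Each $\Ad(a_s)$ has eigenvalues $1,\mu,\mu^{-1}$, where $\mu=(2+\sqrt3)^2$. The fixed vectors $v_1=\mathbf i$ and $v_2=\mathbf k$ are linearly independent.

\begin{definition}
A \emph{buffer} is a translate of the slab $X[0,2\ell]$. A finite cover of a buffer is \emph{deep} if its restriction to each of the two halves factors through $\widehat S$.
\end{definition}

A finite cover of a deep cover is again deep.

\begin{proposition}\label{buffer}
Every deep cover $B$ of a buffer carries a $\Gamma$-connection $\sigma$, trivial on $\partial B$, such that
\[
H^2\big(B,\partial B;(E\otimes\Q)_\sigma\big)=0 .
\]
\end{proposition}

\begin{proof}
Let $B=S_1\cup S_2$ be the decomposition into the preimages of the two halves, and pull $\psi$ back to both. For a positive integer $n$, put $\sigma(e)=a_s^{n\psi(e)}$ for every edge $e$ of $S_s$. This is a connection, trivial on $\partial B$ and on $S_1\cap S_2$.

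Let $M=\mathfrak{sl}_2(\CC)_\sigma$. The trace form identifies $M$ with its dual, so it is enough to show that every $2$-cycle of $(B,\partial B)$ with coefficients in $M$ is zero. Such a cycle is a sum $\zeta_1+\zeta_2$, with $\zeta_s$ a $2$-cycle of $(S_s,\partial S_s)$. On $S_s$ we have
\[
M=\CC v_s\oplus\CC_{\mu^n}\oplus\CC_{\mu^{-n}} .
\]
By Proposition~\ref{twist} and duality, for large $n$ the last two summands carry no non-zero relative $2$-cycles. Hence $\zeta_s$ has coefficients in $\CC v_s$.

On $S_1\cap S_2$ the chains $\partial\zeta_1$ and $\partial\zeta_2$ cancel. As $v_1$ and $v_2$ are independent, both chains vanish there. So $\zeta_s$ is a $2$-cycle of $(S_s,S_s\cap\partial B)$. This pair has no second homology by Lemma~\ref{slabs}\ref{slab 1}, and it has no $3$-cells. Thus $\zeta_s=0$.
\end{proof}

\section{Constructing labelled trees}\label{sec trees}

Let $X_1$ be the cyclic cover of $X$ of degree $18\ell$, with fundamental group $G_1$. The images of $K_0$, $K_{6\ell}$ and $K_{12\ell}$ cut $X_1$ into three slabs. We concentrate on $K_0$. The union of the two slabs adjacent to it is a copy $Y$ of $X[-6\ell,6\ell]$; put $U=\pi_1Y$ and identify $C$ with $\pi_1K_0\leqslant U$. The third slab $Z$ is a union of three consecutive buffers $B_1,B_2,B_3$.

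By Lemma~\ref{slabs}\ref{slab 1} there is a cellular homotopy equivalence $(Y,K_0)\to(\Theta,\Theta_0)$ onto a rose and a subrose. Let $X^+$ be the $2$-complex obtained by attaching $Z$ to $\Theta$ along the restriction of this map to $\partial Z=\partial Y$. Then $\pi_1X^+=G_1$. In the universal cover of $X^+$, the lifts of $\Theta$ and of $\Theta_0$ are trees, indexed by $G_1/U$ and $G_1/C$ respectively. Covers of $X^+$ and connections on them pull back to $Z$, and the pairs $(X^+,\Theta)$ and $(Z,\partial Z)$ have the same relative cochains.

Our first step obtains an action on a tree from a variety of representations, in the manner of Culler--Shalen \cite{CS83}, and then resolves it using Dunwoody's tracks \cite{Dun85}.

\begin{proposition}\label{free quotient}
There are a finite connected cover $X'\to X^+$, deep over each $B_s$, a finitely generated free group $F$ with a basis, and an $F$-connection $\alpha$ on $X'$ such that:
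\begin{enumerate}[(1)]
\item $\alpha$ is trivial over $B_2$;
\item\label{reduced} every edge over $\Theta$ carries a reduced word of length at least two, and these words concatenate without cancellation along every immersed path over $\Theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
The six copies of $\pi_1\widehat S$ are separable in $G_1$, so there is a finite regular cover $\widehat X\to X^+$ that is deep over each $B_s$. Let $\widehat B_s$ be the induced cover of $B_s$, and let $\widehat G=\pi_1\widehat X$.

Suppose that $\Theta$ has $d$ petals. A tuple $\mathbf g\in\SL_2^d$ defines a connection on $\Theta$, and so on its preimage in $\widehat X$. Let $\mathcal V$ be the complex affine variety of $\SL_2$-connections on $\widehat X$ that arise in this way over $\Theta$ and are trivial over $B_2$. We claim that the projection $\mathcal V\to\SL_2^d$ is dominant.

To extend the connection given by $\mathbf g$, we must choose values on the edges of $\widehat B_s$ outside $\partial\widehat B_s$, for $s=1,3$, so that the product around each $2$-cell is trivial. When $\mathbf g=(1,\dots,1)$, the connection $\sigma$ of Proposition~\ref{buffer} is a solution. By Weil's computation \cite{Wei64}, the derivative at $\sigma$ of these equations with respect to the unknown values is the coboundary map
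\[
C^1\big(\widehat B_s,\partial\widehat B_s;\mathfrak{sl}_2(\CC)_\sigma\big)\to C^2\big(\widehat B_s,\partial\widehat B_s;\mathfrak{sl}_2(\CC)_\sigma\big),
\]
which is onto. The implicit function theorem gives a solution for every $\mathbf g$ near $(1,\dots,1)$, and the claim follows. By Chevalley's theorem there is a non-empty Zariski-open set $O\subseteq\SL_2^d$ such that every point of $O$, over any field containing $\CC$, lifts to $\mathcal V$ over a finite extension of that field.

Consider the Bruhat--Tits tree of $\SL_2(\CC((\tau)))$ and its standard vertex $o$, whose link is $\mathbb P^1(\CC)$; see \cite[Chapter II]{Ser80}. Call $\mathbf g$ \emph{good} if the $2d$ segments $[o,g_i^{\pm1}o]$ have length two and start with distinct edges. Good tuples exist: take $g_i=u_i\operatorname{diag}(\tau,\tau^{-1})u_i^{-1}$, where $u_i\in\SL_2(\CC)$ are such that the $2d$ points $u_i\cdot0$, $u_i\cdot\infty$ are distinct. Since the stabiliser of $o$ is open, the good tuples form an open set in the $\tau$-adic topology, and are thus Zariski dense. So some good tuple lies in $O$.

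We obtain a point $\rho$ of $\mathcal V$ over a finite extension $\mathbb K$ of $\CC((\tau))$. The Bruhat--Tits tree $\mathcal T$ of $\SL_2(\mathbb K)$ contains a subdivision of the previous tree. Map the $1$-skeleton of the universal cover of $X^+$ to $\mathcal T$ by sending a vertex $x$ to $\rho(x)o$ and edges to geodesics. This map is $\widehat G$-equivariant and collapses every edge over $B_2$. As the tuple is good, the map is injective on every lift of $\Theta$, and sends each edge of such a lift to a path of length at least two.

Subdivide so that every edge is sent to a vertex or onto an edge, and call the edges of the second kind \emph{essential}. They inherit orientations from an $\SL_2(\mathbb K)$-invariant orientation of $\mathcal T$. The boundary of a $2$-cell is sent to a closed path in a tree, which can be contracted by successively cancelling backtracks. Choose such a sequence of cancellations for each $2$-cell, equivariantly. This pairs up the essential edges around each $2$-cell. Form the graph whose vertices are the essential edges and whose edges are these pairs, and call its components \emph{tracks}. The group $\widehat G$ acts freely and cocompactly on this graph. Hence the stabiliser of a track is finitely generated, and therefore separable.

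Let $e$ and $e'$ be distinct edges of a subdivided lift of $\Theta$ with a common vertex. They have different images in $\mathcal T$, so their tracks $[e]$ and $[e']$ are different. If $[e']=g[e]$ for some $g\in\widehat G$, then there is a finite-index normal subgroup $G'\leqslant\widehat G$ with $g\notin G'\Stab[e]$. There are finitely many orbits of pairs $(e,e')$. We can thus choose a single finite-index normal subgroup $G'$ such that $[e]$ and $[e']$ lie in different $G'$-orbits for every such pair.

Let $X'$ be the cover corresponding to $G'$, and let $F$ be free on the set of $G'$-orbits of tracks. Assign to each positively oriented essential edge the orbit of its track, and to each inessential edge the identity. The chosen cancellations show that the product around each $2$-cell is trivial. Undoing the subdivision gives the required connection $\alpha$.
\end{proof}

To make $\alpha$ integral we place $F$ inside $\Gamma$. For $g\in\SL_2(\R)$ write $\|g\|^2=\tr(gg^{\mathsf T})$. The identity $\mathbf jg^{-1}\mathbf j=-g^{\mathsf T}$ gives
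\begin{equation}\label{trace}
\tr\big((\Ad(g)\mathbf j)\,\mathbf j\big)=-\|g\|^2 .
\end{equation}

\begin{lemma}\label{schottky}
There is a homomorphism $F\to\Gamma$ whose composite with $\Ad$ is injective, and such that
\[
\pm\Ad(w_1)\mathbf j\pm\dots\pm\Ad(w_n)\mathbf j\neq0
\]
for all signs, whenever $n\geqslant1$ and $w_1,\dots,w_n$ are distinct prefixes of a reduced word.
\end{lemma}

\begin{proof}
Let $p=\sqrt{-1}$ in the upper half-plane, so that $\|g\|^2=2\cosh d(p,gp)$. The elements $a_1^ia_2a_1^{-i}$ are hyperbolic and have pairwise disjoint fixed sets at infinity. Send the basis of $F$ to high powers of distinct such elements. For letters $y'\neq y^{-1}$, the Gromov products $(y^{-1}p\mid y'p)_p$ are bounded by a constant $c$ independent of the power. Let $\delta$ be the hyperbolicity constant of the plane, and take the power so large that $d(p,yp)>2c+2\delta+2$ for every letter $y$.

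The usual induction on length gives $(w^{-1}p\mid yp)_p\leqslant c+\delta$ for every reduced word $wy$. Hence $d(p,wyp)\geqslant d(p,wp)+2$, and so $\|wy\|^2\geqslant2\|w\|^2$. In particular, no non-trivial element of $F$ is sent to $\pm1$. In a sum $\sum\pm\|w_i\|^2$, the term of the longest prefix is larger than all the others together. The sum is therefore non-zero, and \eqref{trace} gives the result.
\end{proof}

The buffer $B_2$ has not been used yet. It serves to extend an affine action.

\begin{proposition}\label{affine}
There are a finite-index subgroup $G'\leqslant G_1$, homomorphisms $\alpha\colon G'\to F$ and $f\colon G'\to A$, and an $f$-equivariant map $\lambda\colon G_1/C\to E$ such that for every $g\in G_1$:
\begin{enumerate}[(1)]
\item\label{affine 1} $\alpha$ and $f$ are injective on $G'\cap gUg^{-1}$;
\item\label{affine 2} $\lambda(gC)\neq\lambda(guC)$ for all $u\in U\smallsetminus C$.
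\end{enumerate}
\end{proposition}

\begin{proof}
Take $X'$ and $\alpha$ from Proposition~\ref{free quotient}, put $G'=\pi_1X'$, and write $\alpha$ also for the holonomy. Regard $F$ as a subgroup of $\Gamma$ using Lemma~\ref{schottky}. Define a $\Gamma$-connection $\sigma$ on $X'$ by taking the connection of Proposition~\ref{buffer} over $B_2$ and $\alpha$ elsewhere; the two agree over $\partial B_2$, where both are trivial. Let $\Theta'\subseteq X'$ be the preimage of $\Theta$. Lemma~\ref{slabs}\ref{slab 3}, applied to $B_2\subseteq Z$, gives
\begin{equation}\label{no obstruction}
H^2\big(X',\Theta';(E\otimes\Q)_\sigma\big)=0 .
\end{equation}

The $A$-connections with linear part $\Ad\sigma$ are precisely the $1$-cocycles with coefficients in $E_\sigma$. We define one on the graph $\Theta'$. Let $\theta\in A$ be translation by $\mathbf j$. An edge $e$ over $\Theta_0$ receives the linear map $\Ad\alpha(e)$. Orient the remaining edges, and give an edge carrying the reduced word $y_1y_2\cdots y_n$ the value
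\[
\Ad(y_1)\,\theta\,\Ad(y_2\cdots y_n).
\]
By \eqref{no obstruction}, the corresponding cocycle extends to a rational cocycle on $X'$. Clearing denominators replaces $\theta$ by translation by $\nu\mathbf j$ for some $\nu\geqslant1$, and yields an $A$-connection $\eta$ on $X'$.

Let $f$ be the holonomy of $\eta$. For the lift of $\Theta_0$ indexed by $gC$, choose a vertex $x$ in it and put $\lambda(gC)=\eta(x)\cdot0$. This does not depend on $x$, since $\eta$ is linear over $\Theta_0$, and it is $f$-equivariant.

A non-trivial element $\gamma\in G'\cap gUg^{-1}$ preserves a lift of $\Theta$ and moves each of its vertices $x$. By Proposition~\ref{free quotient}\ref{reduced}, the geodesic from $x$ to $\gamma x$ reads a non-empty reduced word $w$. Now $\alpha(\gamma)$ is conjugate to $w$ and the linear part of $f(\gamma)$ is conjugate to $\Ad(w)$. This proves \ref{affine 1}.

For \ref{affine 2}, take vertices $x$ and $x'$ in the lifts of $\Theta_0$ indexed by $gC$ and $guC$. They lie in the same lift of $\Theta$, and the geodesic between them crosses $n\geqslant1$ edges not over $\Theta_0$. Each of these contributes one translation, placed strictly inside the word of that edge. Therefore
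\[
\eta(x)^{-1}\eta(x')\cdot0=\nu\big(\pm\Ad(w_1)\mathbf j\pm\dots\pm\Ad(w_n)\mathbf j\big),
\]
where the $w_i$ are distinct prefixes of the reduced word read along the geodesic. This vector is non-zero by Lemma~\ref{schottky}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{labelled}]
Let $T$ be the Bass--Serre tree of the decomposition of $X_1$ into three slabs. For $j\in\Z/3$, give the colour $j$ to the edges corresponding to $K_{6\ell j}$. Each vertex of $T$ meets exactly two colours. The edges of colour $0$ are indexed by $G_1/C$. If $v$ is an endpoint of the edge $gC$, then $\Stab(v)\leqslant gUg^{-1}$, and every other edge of colour $0$ at $v$ has the form $guC$ with $u\in U\smallsetminus C$.

A deck transformation of $X_1$ permutes the colours cyclically, so Proposition~\ref{affine} applies to each colour $j$. It gives a finite-index subgroup $G'_j$ and maps $\alpha_j$, $f_j$, $\lambda_j$. Let $G_0=G'_0\cap G'_1\cap G'_2$ and $f=(f_0,f_1,f_2)$, and give an edge $e$ of colour $j$ the label $(j,\lambda_j(e))\in\Omega$. Edges of different colours have different labels by definition, and distinct edges of the same colour at a vertex have different labels by Proposition~\ref{affine}\ref{affine 2}. Every vertex meets a colour $j\in\{0,1\}$, and then $\alpha_j$ and $f_j$ are injective on its stabiliser in $G_0$ by Proposition~\ref{affine}\ref{affine 1}.
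\end{proof}

\section{Reflection groups and cube complexes}\label{sec linear}

We represent $W$ by reflections, following Tits and Vinberg \cite{Vin71}. Although $W$ has infinitely many generators, its Gram matrix can be taken to be polynomial on each copy of $E$, and so of finite rank. Mapping a group to a Coxeter group by reading the walls crossed by a path is the method of Haglund--Wise \cite{HW08}; here it is twisted by $f$.

\begin{proof}[Proof of Proposition~\ref{linear}]
Let $x_1,x_2,x_3$ be the coordinate functions on $E$. The $\Z$-span of $1,x_1,x_2,x_3,q$ is $A$-invariant, and hence so is the span $\mathcal F_0$ of the products of two of these functions. A basis of $\mathcal F_0$ is given by the $14$ polynomials
\[
1,\qquad x_a,\qquad x_ax_b\ \ (a\leqslant b),\qquad x_aq,\qquad q^2 .
\]
Let $\mathcal F\cong\Z^{42}$ be the group of functions on $\Omega$ whose restriction to each copy of $E$ lies in $\mathcal F_0$. The action of $A^3$ on $\mathcal F$ is faithful, since $\mathcal F$ separates the points of $\Omega$.

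For $\omega=(j,p)\in\Omega$ define $b_\omega\in\mathcal F$ by
\[
b_\omega(j',p')=\begin{cases}1-2q(p-p')^2&\text{if }j'=j,\\-1&\text{if }j'\neq j.\end{cases}
\]
Then $b_\omega(\omega)=1$. As $q$ is integer-valued and vanishes only at the origin, $b_\omega(\omega')\leqslant-1$ for all $\omega'\neq\omega$. Let $s_\omega$ act on $\mathcal F$ by
\[
s_\omega u=u-2u(\omega)b_\omega .
\]
This is an involution, and $as_\omega a^{-1}=s_{a\omega}$ for $a\in A^3$. We have thus defined an action of $\Lambda$ on $\mathcal F$.

Let $\mathcal P_\omega$ be the set of $u\in\mathcal F$ such that $u(\omega)<0$ and $u(\omega')\geqslant-u(\omega)$ for all $\omega'\neq\omega$. The constant function $1$ lies in none of these sets, while $s_\omega1\in\mathcal P_\omega$. Suppose that $u\in\mathcal P_\omega$ and $\omega'\neq\omega$, and put $c=u(\omega')$. Then $c>0$ and $u\geqslant-c$ everywhere. So $s_{\omega'}u$ takes the value $-c$ at $\omega'$, and is at least $-c+2c=c$ at every other point. That is, $s_{\omega'}\mathcal P_\omega\subseteq\mathcal P_{\omega'}$. By induction, every non-trivial element of $W$ moves the function $1$. Since $A^3$ fixes $1$ and acts faithfully, the action of $\Lambda$ is faithful.

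Now let $(T,f,\lambda)$ be a labelled tree for a group $G$, and fix a vertex $v$. For $g\in G$, choose an edge path $e_1,\dots,e_n$ from $v$ to $gv$ and put
\[
\Phi(g)=s_{\lambda(e_1)}\cdots s_{\lambda(e_n)}\,f(g)\in\Lambda .
\]
This does not depend on the path, because the $s_\omega$ are involutions, and it is a homomorphism because $\lambda$ is equivariant. If $gv\neq v$, then consecutive edges of the geodesic have distinct labels, so the factor in $W$ is non-trivial. If $gv=v$ and $g\neq1$, then $f(g)\neq1$. Hence $\Phi$ is injective.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cubes}]
Let $P$ be a finite simplicial $2$-complex with fundamental group $G$. Dunwoody's construction \cite{Dun85} gives, for each $i$, a finite family of disjoint two-sided tracks in $P$ such that the tree $T'_i$ dual to their lifts maps equivariantly to $T_i$. The lifts of all $n$ families make the universal cover of $P$ into a wallspace with finitely many orbits of walls. The stabiliser of a wall acts cocompactly on it, so it is finitely generated and hence quasi-convex. By Sageev's theorem \cite{Sag97} (see also \cite{HrW14}), the group $G$ acts cocompactly on the dual CAT(0) cube complex.

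Walls from the same family do not cross, so this complex has dimension at most $n$. It maps equivariantly to $T'_1\times\dots\times T'_n$, and hence to $T_1\times\dots\times T_n$. The action on it is therefore free.
\end{proof}

For a group $F_n\rtimes\Z$ with $n\geqslant2$, every slab is homotopy equivalent to each of its ends. Proposition~\ref{independent} then fails, and we do not know what should replace the buffers. We nevertheless expect the following.

\begin{conjecture}\label{conj}
The virtual degrees of the hyperbolic groups $F_n\rtimes\Z$ are bounded by a constant independent of $n$ and of the monodromy.
\end{conjecture}

By \cite[Theorem 1.1]{KL24}, such a bound would also hold for every hyperbolic and virtually compact special group of rational cohomological dimension at most two whose second $L^2$-Betti number vanishes.

\end{document}
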